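\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A flat band in isotropic elasticity]{A flat band for the periodic
operator of isotropic elasticity in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Lam\'e operator on $\R^2$ with smooth periodic moduli and
density, satisfying $\mu>0$, $\lambda+\mu>0$ and $\rho>0$. We show that it can
have an eigenvalue, so that its spectrum need not be absolutely continuous.
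This is impossible for scalar second order operators in the plane, and for the
Lam\'e operator with constant shear modulus. We also show that an eigenvalue
can occur only when a second order transport equation degenerates.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $L>0$, and let $\lambda,\mu,\rho\in C^\infty(\R^2,\R)$ be periodic with
respect to the lattice $L\Z^2$ and such that
\begin{equation}
\label{eq_pos}
\mu>0,\quad \lambda+\mu>0,\quad \rho>0.
\end{equation}
We study the operator of isotropic elasticity,
\[
\mathcal{L}u=-\rho^{-1}\div\big(\lambda(\div u)I+\mu(\nabla u+\nabla u^T)\big),
\]
which is self-adjoint on $L^2(\R^2,\C^2;\rho\,dx)$ with the domain
$H^2(\R^2,\C^2)$. The first two inequalities in \eqref{eq_pos} say that the
planar elastic energy is strongly convex. In physical terms, $\mathcal{L}$
describes a phononic crystal, and an eigenfunction is a vibration which stays
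localized for all time, although the crystal has no defect.

A Bloch solution with quasimomentum $\kappa\in\C^2$ is a solution of
$\mathcal{L}u=\omega^2u$ for which $e^{-i\kappa\cdot x}u$ is periodic. We
recall the following facts from Floquet theory, see \cite[Chapter 4]{Ku93} and
\cite[Section 6]{Ku16}. The singular continuous spectrum of $\mathcal{L}$ is
empty. For fixed $\omega$, the dimension of the space of Bloch solutions is
bounded for $\kappa\in\R^2$. If $\omega^2$ is not an eigenvalue, this
dimension is zero outside a closed set of measure zero. If $\omega^2$ is an
eigenvalue, then it has infinite multiplicity, and there are non-zero Bloch
solutions for all $\kappa\in\C^2$. One speaks then of a flat band.

Flat bands have been excluded for many periodic operators of mathematical
physics, beginning with the work of Thomas \cite{Th} on the Schr\"odinger
operator. Magnetic potentials are treated in \cite{BS99, So}, arbitrary smooth
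metrics in the plane in \cite{Mo98}, and isotropic Maxwell equations in
\cite{Mo00}. For variable metrics in higher dimensions, see \cite{Fr, KU} and
the recent generic result \cite{Gen}. The scalar example of Filonov \cite{Fi}
has H\"older coefficients and rests on the failure of unique continuation.
That mechanism is not available for $\mathcal{L}$, see \cite{AITY}.

For isotropic elasticity, Birman and Suslina \cite{BS02} proved absolute
continuity when the shear modulus $\mu$ is constant, see also the survey
\cite{Su}. Kuchment and Levendorski\u{\i} \cite{KL} observed that the method
of Thomas, when applied to systems, meets an obstacle in the form of a
holomorphic bundle on a two-dimensional torus. As far as we know, the question
whether the spectrum is absolutely continuous for every smooth $\mu$ has been
open in all dimensions $\ge 2$. Our main result answers it negatively in the
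plane.

\begin{thm}
\label{thm_main}
There exist $L>0$ and $L\Z^2$--periodic functions
$\lambda,\mu,\rho\in C^\infty(\R^2,\R)$, satisfying \eqref{eq_pos}, such that
$\mathcal{L}$ has a positive eigenvalue of infinite multiplicity.
\end{thm}

The proof starts from an idea of Krupchyk, Lassas and Uhlmann \cite{KLU}. The
amplitudes of complex geometric optics solutions for the biharmonic operator
satisfy $T^2a=0$, where $T$ is an operator of Cauchy--Riemann type. The
amplitudes with $Ta\ne0$ have no counterpart for the Laplacian, and they are
used in \cite{KLU} to remove the gauge obstruction in an inverse problem. The
Lam\'e operator also has double complex characteristics. With $z=x_1+ix_2$,
$\p=\p_z$ and $\db=\p_{\bar z}$, its transport equation is
\begin{equation}
\label{eq_transport}
\db(\beta^{-1}\db a)+(\db^2\mu^{-1})a=0,\qquad
\beta=\frac{\mu(\lambda+\mu)}{2(\lambda+2\mu)},
\end{equation}
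compare with \cite{ER}. We use the additional amplitudes to remove a
topological obstruction. All zeros of a solution of a scalar first order
equation $\db a+ba=0$ have positive index, whereas a solution of
\eqref{eq_transport} may vanish like $\bar z$. One such zero in each cell
gives a line bundle of positive degree, and the Riemann--Roch theorem will
then supply the Bloch solutions.

Our second result shows that every flat band is caused by
\eqref{eq_transport}. Consider the following condition, which does not involve
$\rho$,
\begin{itemize}
\item[\textbf{(A)}] there is $c\in\C$ such that \eqref{eq_transport} has no
solution $a\not\equiv0$ with $e^{-c\bar z}a$ periodic.
\end{itemize}

\begin{thm}
\label{thm_ac}
If (A) holds, then the spectrum of $\mathcal{L}$ is purely absolutely
continuous for every smooth periodic $\rho>0$. The condition (A) holds when
$\|\beta\|_{L^\infty}\|\db^2\mu^{-1}\|_{L^\infty}<\pi^2/(2L^2)$. It also holds
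on a $C^\infty$--open and dense set of periodic pairs $(\lambda,\mu)$
satisfying \eqref{eq_pos}.
\end{thm}

In the medium of Theorem \ref{thm_main} the density is not constant, and
$\lambda+\mu$ is small on most of the cell. We do not settle the problem under
the additional restrictions $\rho=1$ or $3\lambda+2\mu>0$, nor in dimension
three.

Let us indicate the origin of the other ingredients. Flat bands made of
holomorphic sections appear in \cite{DN} for magnetic fields of non-zero flux,
and in \cite{TKV, BEWZ} for a model of twisted bilayer graphene. A scalar
model of the form $\db^2+V$ is discussed in \cite{GZ}. Lemma
\ref{lem_laplace} below is a version, for real-linear systems, of the Laplace
transformation used in \cite{NV} for magnetic Schr\"odinger operators. It
leads to generalized analytic functions \cite{Ve}. Our gluing of solutions of
an underdetermined equation is in the spirit of \cite{Co}, and uses the
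algebraic inversion of \cite[Section 2.3.8]{Gr}.

In Section 2 we reduce the Lam\'e equation to a first order system and prove
Theorem \ref{thm_ac}. Section 3 gives three equations for the coefficients
which guarantee a flat band. These equations are solved in a disc in Section
4, and on the whole torus in Section 5.

\section{The transport equation and a Carleman estimate}

Let $\T=\C/L(\Z+i\Z)$. Rescaling $\rho$, we always take $\omega^2=4$. For a
real displacement $u$, put $w=u_1-iu_2$. The stress tensor $S$ satisfies
$S_{11}+S_{22}=4(\lambda+\mu)\Re\db w$ and
$S_{11}-S_{22}-2iS_{12}=4\mu\p w$. Hence, $\mathcal{L}u=4u$ reads
\begin{equation}
\label{eq_lame}
\db(\mu\p w)+\p P+\rho w=0,\qquad P=(\lambda+\mu)\Re\db w.
\end{equation}
We set
\[
\nu=\frac1\mu,\quad \theta=\beta\nu\in(0,\tfrac12),\quad
V=\nu\,\p\db\log\nu+\nu^2\rho .
\]
For $\Psi=(s,\Pi)$ and $\Psi'=(s',\Pi')$, with values in $\C^2$, we write
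$\Pi_0=\Pi-s\db\nu$ and $\Pi_0'=\Pi'-s'\db\nu$, and define
\begin{gather*}
\D\Psi=\big(\db s+\beta\Pi,\ \db\Pi-(\db^2\nu)s\big),\qquad
[\Psi',\Psi]=\Pi's-s'\Pi,\\
h(\Psi',\Psi)=\mu\Pi_0'\overline{\Pi_0}-\beta\Pi'\overline{\Pi}+Vs'\bar s.
\end{gather*}
The equation $\D\Psi=0$ is equivalent to \eqref{eq_transport} for $a=s$, and
\begin{equation}
\label{eq_wronskian}
\db[\Psi',\Psi]=[\D\Psi',\Psi]+[\Psi',\D\Psi].
\end{equation}

\begin{lem}
\label{lem_system}
The map $\Psi\mapsto w=\nu s$ is a bijection from the solutions of
\begin{equation}
\label{eq_system}
[\Psi',\D\Psi]=h(\Psi',\Psi)\quad\textrm{for all }\Psi'\in\C^2
\end{equation}
onto the solutions of \eqref{eq_lame}.
\end{lem}

\begin{proof}
The system \eqref{eq_system} consists of the equations
\[
\db s=\mu\overline{\Pi_0}-2\beta\Re\Pi,\qquad
\db\Pi-(\db^2\nu)s=\mu(\db\nu)\overline{\Pi_0}-V\bar s .
\]
Since $2\beta<\mu$, the first one determines $\Pi$ from $s$. Its solution is
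$\Pi_0=\nu(P+\overline{\db s})$, because for this choice
$\Re\Pi=\nu P+\Re\db w=P/(2\beta)$. The second equation then becomes
$\db\Pi_0=P\db\nu-V\bar s$, whose complex conjugate is
\[
\p(\nu\db s)+\nu\p P+Vs=0 .
\]
As $\nu\db(\mu\p w)=\p(\nu\db s)+\nu(\p\db\log\nu)s$, this is
\eqref{eq_lame} multiplied by $\nu$.
\end{proof}

Thus \eqref{eq_lame} has the form $\D\Psi=B\overline\Psi$, with a smooth
periodic matrix $B$. Extending the maps $u\mapsto\Psi$ and
$u\mapsto\overline\Psi$ complex linearly, we associate to each non-zero
complex Bloch solution $u$ a non-zero solution of
\[
\mathcal{P}(\Psi_1,\Psi_2):=(\D\Psi_1-B\Psi_2,\
\overline{\D}\Psi_2-\overline B\Psi_1)=0,
\]
with the same quasimomentum. We have the following Carleman estimate, with a
linear weight.

\begin{prop}
\label{prop_carleman}
Let $c$ be as in (A). For $j\in(2\pi/L)\Z^2$, let
$\phi_j=c\bar z+(\bar c+\p(ij\cdot x))z$. Then for all $|j|$ large enough,
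\[
\|\mathbf\Psi\|_{L^2(\T)}\le
C\|e^{-\phi_j}\mathcal{P}e^{\phi_j}\mathbf\Psi\|_{L^2(\T)},\qquad
\mathbf\Psi\in H^1(\T,\C^4).
\]
\end{prop}

\begin{proof}
The operator $\D+c$ on $\T$ has index zero and is injective by (A). Let $K$ be
its inverse, which is compact on $L^2$. The diagonal entries of
$e^{-\phi_j}\mathcal{P}e^{\phi_j}$ have the inverses $K$ and
$K_j=e^{-ij\cdot x}\overline Ke^{ij\cdot x}$. The operators $K_j$ are
uniformly bounded. They tend to zero strongly, since $e^{ij\cdot x}f\to0$
weakly for each $f\in L^2$. Therefore $\|K_j\overline BKB\|\to0$, and the
estimate follows by eliminating $\Psi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ac}]
Zero is not an eigenvalue, by \eqref{eq_pos}. At a positive eigenvalue there
would be non-zero Bloch solutions for all complex quasimomenta, contradicting
Proposition \ref{prop_carleman}. Next, choose $c$ at the distance
$\pi/(\sqrt2L)$ from the spectrum of $-\db$ on $\T$. If $(\D+c)\Psi=0$, then
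$\|s\|\le 2L^2\pi^{-2}\|\beta\|_{L^\infty}\|\db^2\nu\|_{L^\infty}\|s\|$, which
gives the second statement. Invertibility of $\D+c$ is an open condition.
Finally, replace $\beta$ by $\alpha\beta$, $\alpha\in\C$. The resulting
operator is invertible for small $\alpha$, and hence outside a discrete set,
by the analytic Fredholm theorem. Letting $\alpha\to1$ along the real axis, we
get the density.
\end{proof}

\section{Construction of Bloch solutions}

Let $\sigma$ be a local solution of the transport equation $\D\sigma=0$, and
assume that $H:=h(\sigma,\sigma)>0$. Define $\sigma^\perp$ and $q$ by
\[
h(\sigma,\sigma^\perp)=0,\quad[\sigma,\sigma^\perp]=1,\quad
q=[\sigma^\perp,\D\sigma^\perp].
\]
Then $Hh(\sigma^\perp,\sigma^\perp)=\det h$, and $[\sigma,\D\sigma^\perp]=0$
by \eqref{eq_wronskian}. For $\Psi=a\sigma+\psi\sigma^\perp$, the system
\eqref{eq_system} becomes
\begin{equation}
\label{eq_frame}
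\db\psi=H\bar a,\qquad \db a=q\psi-h(\sigma^\perp,\sigma^\perp)\bar\psi .
\end{equation}

\begin{lem}
\label{lem_laplace}
Assume that there is a function $G$ such that
\begin{equation}
\label{eq_HG}
\db G=-H^2\bar q,\qquad \p\db\log H+\det h+|G|^2H^{-2}=0 .
\end{equation}
Then for every solution $f$ of
\begin{equation}
\label{eq_vekua}
\db f+H^{-1}\overline G\,\bar f=0,
\end{equation}
the functions $\psi=H\bar f$ and $a=H^{-1}\p(Hf)$ satisfy \eqref{eq_frame}.
\end{lem}

\begin{proof}
The first equation is clear. Using \eqref{eq_vekua} twice, we get
\[
\db a=H^{-1}\p(H\db f)+(\p\db\log H)f
=-H^{-1}\overline{\db G}\,\bar f+\big(|G|^2H^{-2}+\p\db\log H\big)f .
\]
By \eqref{eq_HG}, this is equal to $qH\bar f-(\det h)f$.
\end{proof}

If $\sigma$ is multiplied by a non-vanishing holomorphic function $\chi$, then
\eqref{eq_HG}, \eqref{eq_vekua} and $\Psi$ are preserved when $H,G,f$ are
replaced by $|\chi|^2H$, $\chi^2G$, $f/\chi$.

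Let us write \eqref{eq_HG} explicitly when $\sigma=y\sigma_0$, with
$\sigma_0=(1,A)$ and $y\ne0$. Let $e=(0,1)$, and set
\begin{equation}
\label{eq_eta}
\begin{aligned}
\eta&=h(\sigma_0,\sigma_0)
=\mu|A-\db\nu|^2-\beta|A|^2+\nu\,\p\db\log\nu+\nu^2\rho,\\
X&=h(\sigma_0,e)=\mu(A-\db\nu)-\beta A .
\end{aligned}
\end{equation}
The equation $\D\sigma=0$ means that $\db y=-\beta Ay$ and
\begin{equation}
\label{eq_S1}
\db(A-\db\nu)=\beta A^2 .
\end{equation}
We have $H=|y|^2\eta$, $\det h=(\mu-\beta)\eta-|X|^2$ and
$\sigma^\perp=(\overline X\sigma_0-\eta e)/(y\eta)$. Since
$\D\sigma_0=\beta A\sigma_0$, $\D e=\beta(\sigma_0-Ae)$ and
$[\sigma_0,e]=-1$, we obtain
\[
H^2q=\bar y^2\big(\overline X\db\eta-\eta\db\overline X
-2\beta A\overline X\eta+\beta\eta^2\big).
\]
Thus, with $G=y^2\Gamma$, the equations \eqref{eq_HG} take the form
\begin{gather}
\label{eq_S2}
\db\Gamma-2\beta A\Gamma=\eta\p X-X\p\eta+2\beta\overline AX\eta-\beta\eta^2,\\
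\label{eq_S3}
\p\db\log\eta-2\Re\p(\beta A)+(\mu-\beta)\eta-|X|^2+|\Gamma|^2\eta^{-2}=0 .
\end{gather}

\begin{prop}
\label{prop_flat}
Let $\lambda,\mu,\rho\in C^\infty(\T)$ satisfy \eqref{eq_pos}, let
$A,\Gamma\in C^\infty(\T\setminus\{0\})$, and let $\eta,X$ be given by
\eqref{eq_eta}. Assume that $\eta>0$ and \eqref{eq_S1}--\eqref{eq_S3} hold
away from $0$ and from finitely many other points $z_j$. Assume also that
\begin{itemize}
\item[(i)] near $0$, the equation $\db y=-\beta Ay$ has a solution
$y=\bar zY$, with $Y$ smooth and positive, such that $yA$ and $|y|^2\eta$
extend to smooth non-vanishing functions, and $y^2\Gamma$ is bounded;
\item[(ii)] near $z_j$, we have $X=0$, and for some integer $d_j\ge1$, the
function $|z-z_j|^{-2d_j}\eta$ is smooth and positive, and
$(z-z_j)^{-2d_j}\Gamma$ is smooth.
\end{itemize}
Then $4$ is an eigenvalue of $\mathcal{L}$.
\end{prop}

\begin{proof}
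Consider the local sections $\sigma=y\sigma_0$, where $y$ is a non-vanishing
solution of $\db y=-\beta Ay$ away from $0$, and is as in (i) near $0$. They
are smooth, do not vanish, and differ by holomorphic factors. Hence, they are
the holomorphic frames of a line bundle $\ell\subset\T\times\C^2$. The
projection to the first coordinate is a smooth section of $\ell^{-1}$. Its
only zero is at $0$, and has index $-1$. Therefore, $\deg\ell=1$.

Near $0$, the function $G$ is bounded and $H^2\bar q$ is smooth, so $G$ is
smooth by \eqref{eq_HG}. Near $z_j$, which we take as the origin of the
coordinate, put $f=z^{-d_j}\tilde f$ and $H=|z|^{2d_j}\tilde H$. Then
\eqref{eq_vekua} becomes
\[
\db\tilde f+\tilde H^{-1}\overline{z^{-2d_j}G}\ \overline{\tilde f}=0,
\]
and the coefficient is smooth by (ii). Thus, \eqref{eq_vekua} is a real-linear
Cauchy--Riemann equation with smooth coefficients on the line bundle
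$\ell(\sum d_jz_j)$. By the Riemann--Roch theorem
\cite[Theorem C.1.10]{MS}, the real index of such an equation on a torus is
twice the degree of the bundle. So the solutions form a space of real
dimension at least $2+2\sum d_j$.

By Lemma \ref{lem_laplace}, each solution $f$ gives a smooth solution $\Psi$
of \eqref{eq_system} away from the points $z_j$, and $\Psi$ determines $f$.
Near $z_j$, the vector $\sigma^\perp=-e/y$ is smooth, and so are $q$,
$h(\sigma^\perp,\sigma^\perp)$ and
$\psi=z^{d_j}\tilde H\overline{\tilde f}$. By \eqref{eq_frame}, $\db a$
extends smoothly across $z_j$, while
$a=z^{-d_j}\tilde H^{-1}\p(\tilde H\tilde f)$. Hence, $a$ is the sum of a
smooth function and a meromorphic function with a pole of order at most $d_j$.
The pole is removed by $2d_j$ real-linear conditions on $f$. By Lemma
\ref{lem_system}, the real solutions of $\mathcal{L}u=4u$ on $\T$ form a space
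of dimension at least two.

The same argument on the covering torus $\C/JL(\Z+i\Z)$, $J=1,2,\dots$, gives
dimension at least $2J^2$. This dimension is the sum of the dimensions of the
spaces of Bloch solutions over the $J^2$ classes
$\kappa\in\frac{2\pi}{JL}\Z^2/\frac{2\pi}L\Z^2$. A closed set of measure zero
contains $o(J^2)$ of these classes. Therefore, $4$ is an eigenvalue.
\end{proof}

From now on we regard $\nu>0$, $\theta$, $A$, $\eta$ and $\Gamma$ as the
unknowns in \eqref{eq_S1}--\eqref{eq_S3}. The medium is recovered from
$\mu=1/\nu$, $\lambda+\mu=2\theta\mu/(1-2\theta)$ and \eqref{eq_eta}. We have
to ensure that $0<\theta<1/2$ and $\rho>0$.

\section{Radial solutions, needed to create a zero of the amplitude}

Let $t=|z|^2$. A dot denotes the derivative with respect to the time
$\tau=\log t$, so that $\db f=\dot f/\bar z$ and $\p f=\dot f/z$ for a
function $f$ of $t$. Let $\nu,\theta,p,E,\gamma$ be real functions of $t$, with
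$\nu,E>0$, and put
\begin{equation}
\label{eq_ansatz}
\begin{gathered}
n=\dot\nu/\nu,\quad \zeta=p+n,\quad \xi=p-\theta\zeta,\\
A=\frac{\nu\zeta}{\bar z},\quad \eta=\frac{\nu E}t,\quad
\Gamma=\frac{\eta(\gamma+\xi)}z,\quad k=\frac{\dot\eta}\eta-2\theta\zeta,\quad
R=t\nu\rho .
\end{gathered}
\end{equation}
Then $X=\xi/\bar z$, and we arrive at the system
\begin{equation}
\label{eq_ode}
\begin{aligned}
\dot n&=E-p^2+\theta\zeta^2-R,\\
\dot p&=p(1-n)+\theta\zeta^2,\\
\dot E&=E(k+1-n+2\theta\zeta),\\
\dot k&=-(1-\theta)E-\gamma(\gamma+2\xi),\\
\dot\gamma&=-\theta E-k(\gamma+2\xi).
\end{aligned}
\end{equation}
These are, in order, \eqref{eq_eta}, \eqref{eq_S1}, the definition of $k$,
\eqref{eq_S3} and \eqref{eq_S2}. We view \eqref{eq_ode} as a control system
for the state $(n,p,E,k,\gamma)$, with the controls $\theta\in(0,1/2)$ and
$R>0$. It is invariant under dilations of $t$, and determines $\nu$ up to a
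constant factor.

\begin{lem}
\label{lem_center}
Let $\theta<1/2$ be a constant close to $1/2$. Then \eqref{eq_ode} has a
solution for small $t\ge0$, smooth in $t$, which starts at
\[
\Sigma_\theta=\Big(0,\,-\frac1\theta,\,\frac{1-\theta}{\theta^2},\,1,\,
\frac{1-\theta}\theta\Big).
\]
The corresponding medium is smooth near $z=0$, and satisfies \eqref{eq_pos}
and the condition (i) of Proposition \ref{prop_flat}.
\end{lem}

\begin{proof}
Replace the first equation of \eqref{eq_ode} by $\dot n=n$. Then
$\Sigma_\theta$ is an equilibrium, at which $\gamma+\xi=0$. The linearization
is block triangular, with the eigenvalues $1$, $-1$,
$\pm i(1-\theta)/\theta$, $-1$. The unstable manifold is a smooth curve,
parametrized by $n$. We take $n=-t$, and define $R$ by the first equation of
\eqref{eq_ode}. Then $R$ is smooth in $t$ and $R(0)=0$. For $\theta=1/2$ we
have, up to $\mathcal{O}(t^2)$,
\[
p=-2,\quad E=2-t,\quad k=\gamma=1-t/2,\quad R=2t .
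\]
The unstable eigenvector is continuous in $\theta$. Hence,
$\rho=R/(t\nu)$ is smooth and positive near $0$, for $\theta$ close to $1/2$.

Since $\theta\zeta=-1+\mathcal{O}(t)$, the equation
$\dot Y=-(1+\theta\zeta)Y$ has a smooth positive solution, and $y=\bar zY$
satisfies $\db y=-\beta Ay$. Finally, $yA=Y\nu\zeta$, $|y|^2\eta=Y^2\nu E$,
and $y^2\Gamma=\mathcal{O}(|z|)$, as $\gamma+\xi=\mathcal{O}(t)$.
\end{proof}

We call a smooth solution of \eqref{eq_ode} on an interval $0<t\le t_1$
\emph{admissible} if $0<\theta<1/2$, $R>0$, and near $t=0$ it is a dilation of
a solution from Lemma \ref{lem_center}. We would like to steer an admissible
solution towards the one given by $\nu=1$, $\theta=p=\gamma=0$ and
\begin{equation}
\label{eq_liouville}
\eta=\eta_\infty:=\frac{2m^2t^{m-1}}{(1+t^m)^2},
\end{equation}
where $m$ is an integer. Its orbit is the curve $(k+1)^2+2E=m^2$, $E>0$.

\begin{prop}
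\label{prop_core}
There are an integer $m\ge3$ and $t_0>0$, with $\dot\eta_\infty<0$ for
$t\ge t_0$, such that the following holds. Let $S_0$ be the value of
$(E,k,\gamma)$ at $t_0$ for the solution \eqref{eq_liouville}, and let $S$ be
sufficiently close to $S_0$ and have $\gamma>0$. Then there are admissible
solutions with $n=p=0$ on a final interval, whose final value of
$(E,k,\gamma)$ is arbitrarily close to $S$.
\end{prop}

\begin{proof}
Let $\mathcal{R}$ be the closure of the set of final states of admissible
solutions. By Lemma \ref{lem_center}, it contains
$\Sigma_{1/2}=(0,-2,2,1,1)$. The right hand side of \eqref{eq_ode} is affine
in $(\theta,R)$, so the solutions depend continuously on the initial state and
on the controls in $L^1$. Hence, we remain in $\mathcal{R}$ if we follow
\eqref{eq_ode} with piecewise continuous controls $0\le\theta\le1/2$,
$R\ge0$. Taking $R$ large on a short interval, we see that we also remain in
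$\mathcal{R}$ if we decrease $n$ and keep the other variables fixed.

\emph{Step 1.} Starting from $\Sigma_{1/2}$ at the time $\tau=0$, decrease $n$
to $-M$, where $M\ge1$. Then keep $n=-M$ and $\theta=1/2$. This requires
$R=E-p^2+\frac12(p-M)^2$, which is positive for $-2\le p\le0$. The equality
$\gamma=k$ is preserved, and
\begin{equation}
\label{eq_step1}
\dot p=\tfrac12\big((p+1)^2+M^2-1\big),\quad \dot E=E(k+1+p),\quad
\dot k=-\tfrac12E-k(k+p+M).
\end{equation}
As long as $k\ge0$ and $p\le0$, we have $k\le1$ and the solution does not blow
up. Moreover, $\dot k<0$ when $k=0$.

We claim that $k$ reaches zero when $M=1$. In this case $p=-1-2/s$, where
$s=\tau+2$, and the functions $Q=kE$ and $v=s^2E$ satisfy
$\dot Q=-v^2/(2s^4)$, $\dot v=s^2Q$. If $k$ stayed positive, then $v$ would be
increasing on $[2,\infty)$, and
\[
Q(s)\ge\int_s^\infty\frac{v(s')^2}{2s'^4}\,ds'\ge\frac{v(s)^2}{6s^3}.
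\]
Thus $\dot v\ge v^2/(6s)$, and $v$ would blow up in finite time. The claim
follows.

For $M>1$, the function $p$ reaches zero at a time $T(M)\le4/(M^2-1)$. By the
claim, $k$ vanishes before that time if $M$ is close to $1$. If $M$ is large,
then $k$ stays close to $1$ on $[0,T(M)]$. Let $M_0>1$ be the largest value of
$M$ for which $k$ has a zero in $[0,T(M)]$. Since the zeros are transversal,
for $M=M_0$ the only zero is $T(M_0)$. We obtain a continuous family of states
\[
(-M,0,E_M,k_M,k_M)\in\mathcal{R},\quad M\ge M_0,
\]
with $E_M>0$, $k_{M_0}=0$, and $k_M>0$ for $M>M_0$.

\emph{Step 2.} Now take $\theta=0$. Then $p=0$ is preserved, and
\[
\dot n=E-R,\quad \dot E=E(k+1-n),\quad \dot k=-E-\gamma^2,\quad
\dot\gamma=-k\gamma .
\]
Starting from $(-N,0,E_*,\gamma_*,\gamma_*)$, where $N>0$, use $R=0$ until
$n=0$, and then use $R=E$, which keeps $n=0$, for a time $\tau_*>0$. Denote
the final value of $(E,k,\gamma)$ by $\Lambda(E_*,\gamma_*,N,\tau_*)$.

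Let first $\gamma_*=0$. While $R=0$, we have $k=-N-n$ and
$E=E_*+(n+N)(1-n)$. So $n$ reaches zero transversally, with $k=-N$ and
$E=E_*+N$. Afterwards the quantity
\[
I=(k+1)^2+2E=N^2+1+2E_*
\]
is constant. Choose $N_0>M_0$ so that $N_0^2+1+2E_{M_0}=m^2$ with an integer
$m\ge3$, and let $S_0=\Lambda(E_{M_0},0,N_0,1)$. This is the value of the
solution \eqref{eq_liouville} at some $t_0$. For $t\ge t_0$ we have
$\dot\eta_\infty/\eta_\infty=k<0$.

The map $\Lambda$ is smooth near $(E_{M_0},0,N_0,1)$, and its component
$\gamma$ is $\gamma_*$ times a smooth positive function. When $\gamma_*=0$, we
have $\p_NI\ne0$, $\p_{\tau_*}I=0$ and $\p_{\tau_*}k\ne0$. By the implicit
function theorem, the equation $\Lambda=S$ determines $\gamma_*$, $N$,
$\tau_*$ as smooth functions of $(S,E_*)$ near $(S_0,E_{M_0})$. Fix
$M_1>M_0$ close to $M_0$. If $S$ is close to $S_0$ and has $\gamma>0$, then
\[
N(S,E_M)>M_1,\quad 0<\gamma_*(S,E_M)<k_{M_1}\quad\textrm{for }M_0\le M\le M_1 .
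\]
Hence, $\gamma_*(S,E_M)=k_M$ for some such $M$. Decreasing $n$ from $-M$ to
$-N$ between the two steps, we conclude that $(0,0,S)\in\mathcal{R}$.

\emph{Step 3.} It remains to attain $n=p=0$ exactly. Prolong Step 2 for a
short time with $R=0$, so that $n>0$. Then stop Step 1 slightly before $T(M)$,
keeping all the later controls. The sign of $p$ is preserved when $\theta=0$.
Thus, $\mathcal{R}$ contains states arbitrarily close to $(0,0,S)$ with $n>0$
and $p<0$, and so there are admissible solutions ending at such states. Near
$(0,0,S)$, the condition $R>0$ only requires $\dot n$ to be less than a
positive quantity. We may therefore prolong these solutions, in an arbitrarily
short time, to admissible ones which end with $n=0$, $\theta=1/4$ and $p<0$.

Fix a short time interval and a bump function $\chi\not\equiv0$ on it. There
we use $\theta=1/4$ and $n=b\chi$, $0\le b\le b_0$, where $b_0>0$ is so small
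that $R>0$ for all initial states near $(0,0,S)$. The final value of $p$ is
negative if $b=0$. It is positive if $b=b_0$, provided that the initial value
of $p$ is close enough to zero. For some $b$ it vanishes, and we continue with
$n=p=0$.
\end{proof}

\section{Determining the periodic medium}

We use polar coordinates $z=re^{i\varphi}$. Where $\nu=1$ and $A=0$, we have
$\rho=\eta$, and \eqref{eq_S2} reads $\db\Gamma=-\theta\eta^2$. So locally
$\Gamma=\p(W-\eta)$ with $W$ real. The system
\eqref{eq_S1}--\eqref{eq_S3} is then equivalent to the single equation
\begin{equation}
\label{eq_F}
\mathcal{F}(U):=\eta\Delta W-2\nabla W\cdot\nabla\eta+|\nabla W|^2+4\eta^3=0,
\qquad U=(W,\eta),
\end{equation}
together with the formula
\begin{equation}
\label{eq_theta}
\theta=\frac{\Delta(\eta-W)}{4\eta^2}.
\end{equation}
For $W=\eta$, \eqref{eq_F} is the Liouville equation $\p\db\log\eta+\eta=0$.
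With $m$ from Proposition \ref{prop_core}, it has the periodic solutions
\[
\eta_L=\frac{2|\Phi_L'|^2}{(1+|\Phi_L|^2)^2},\qquad
\Phi_L(z)=\sum_{l\in L(\Z+i\Z)}(z-l)^{-m}.
\]
As $L\to\infty$, we have $\eta_L\to\eta_\infty$ in
$C^\infty(\C\setminus\{0\})$. Let $r_0=\sqrt{t_0}$, so that
$\p_r\eta_\infty<0$ for $r\ge r_0$. We first make $\theta$ positive on an
annulus.

\begin{lem}
\label{lem_collar}
There is $r_3>r_0$ such that for all small $\delta>0$ and all large
$L\le\infty$, the equation \eqref{eq_F} has a smooth solution $U_{L,\delta}$
on $r_0\le r\le r_3$, which agrees with $(\eta_L,\eta_L)$ to infinite order at
$r=r_3$, and has $0<\theta<1/4$ for $r<r_3$. In $C^\infty$, we have
$U_{L,\delta}\to U_{\infty,\delta}$ as $L\to\infty$, and
$U_{\infty,\delta}\to(\eta_\infty,\eta_\infty)$ as $\delta\to0$. The solution
$U_{L,\delta}$ is invariant under $z\mapsto\bar z$. The solution
$U_{\infty,\delta}$ is radial, with $\gamma>0$ at $r_0$.
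\end{lem}

\begin{proof}
Let $r_0<r_3\le r_0+1$, $d=r_3-r$ and $\chi=e^{-1/d}$. Put
$W=\eta_L+\delta\chi$ and $\eta=\eta_L+v$. Then \eqref{eq_F} becomes
\[
2\nabla W\cdot\nabla v=v\Delta W+4(\eta^3-\eta_L^3)
+\delta\eta_L\Delta\chi+\delta^2|\nabla\chi|^2 .
\]
For small $\delta$ and large $L$ we have $\p_rW<0$, and we solve this equation
along characteristics, with $v=0$ at $r=r_3$. The solution is smooth, flat at
$r_3$, and has the stated convergence and symmetry properties. We may write
\[
\p_rv=b_1\p_\varphi v+b_0v
+\delta\Big(\frac{\eta_L}{2\p_rW}\chi''+b_2\chi'\Big),
\]
where the $b_j$ are bounded with all derivatives, uniformly in $r_3$, $\delta$
and $L$. Notice that $\chi^{(j)}=(-1)^jd^{-2j}(1+\mathcal{O}(d))\chi$.
Differentiating in $\varphi$ and using Gronwall's inequality along the
characteristics, we get $\p_\varphi^jv=\mathcal{O}(\delta d^{-2}\chi)$ for
$j\le2$. The equation then shows that $\p_rv$ and $\p_r\p_\varphi v$ are
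$\mathcal{O}(\delta d^{-4}\chi)$. Differentiating it in $r$, we obtain
\[
\Delta(\eta-W)=\Delta(v-\delta\chi)
=\delta d^{-6}\chi\Big(\frac{\eta_L}{2|\p_rW|}+\mathcal{O}(d)\Big).
\]
This is positive if $r_3-r_0$ is small, and $\theta=\mathcal{O}(\delta)$.
Finally, for $L=\infty$, the function $\eta\gamma=\dot W-\dot\eta$ has the
derivative $-t\theta\eta^2<0$ and vanishes at $r_3$. Hence, $\gamma>0$ at
$r_0$.
\end{proof}

Fix $r_0<r_1<r_2<r_3$, and let $\mathcal{K}=\{r_1\le r\le r_2\}$. On this
annulus any two nearby solutions can be glued together. We use the following
form of the Nash--Moser theorem \cite[Theorem III.1.1.3]{Ha}: a smooth tame
map between open subsets of tame Fr\'echet spaces, whose derivative has a
smooth tame family of right inverses, is open.

\begin{prop}
\label{prop_glue}
Let $U$ be sufficiently close to $U_0=(\eta_\infty,\eta_\infty)$ in
$C^\infty(\mathcal{K})$, and let $U_j^\pm$ be solutions of \eqref{eq_F} which
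tend to $U$ in $C^\infty(\mathcal{K})$. Then for large $j$ there are solutions
$U_j\to U$, which agree to infinite order with $U_j^-$ at $r=r_1$ and with
$U_j^+$ at $r=r_2$.
\end{prop}

\begin{proof}
We first show that, for $U$ near $U_0$, the derivative $\mathcal{F}'(U)$ has a
right inverse which is a differential operator, whose coefficients are smooth
functions of the point and of a finite jet of $U$. The transposes of the
derivatives of $\mathcal{F}$ in $\eta$ and in $W$ are
\begin{align*}
\mathcal{M}_1f&=2\nabla W\cdot\nabla f+(3\Delta W+12\eta^2)f,\\
\mathcal{M}_2f&=\Delta(\eta f)-2\div(f\nabla(W-\eta)).
\end{align*}
It suffices to show that $1$ belongs to the left ideal $\mathcal{I}$ generated
by $\mathcal{M}_1$ and $\mathcal{M}_2$ in the ring of such operators.

Dividing $\mathcal{M}_1$ by $2\p_rW$, we get an element
$Z=\p_r+c_1\p_\varphi+c_0$ of $\mathcal{I}$. We use it to eliminate $\p_r$
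from $\mathcal{M}_2$, and divide by the leading coefficient
$\eta(c_1^2+r^{-2})$. This gives
$Q=\p_\varphi^2+q_1\p_\varphi+q_0\in\mathcal{I}$. The commutator $ZQ-QZ$ has
order at most two and does not contain $\p_r$. Subtracting a multiple of $Q$,
we get $e_1\p_\varphi+e_0\in\mathcal{I}$.

Let us compute these operators at $U_0$. The Liouville equation gives
$3\Delta\eta_\infty+12\eta_\infty^2=3|\nabla\eta_\infty|^2/\eta_\infty$. Hence,
$Z=\eta_\infty^{-3/2}\circ\p_r\circ\eta_\infty^{3/2}$ and
$\mathcal{M}_2=\Delta\circ\eta_\infty$. Since $\eta_\infty^{-1/2}$ is a
multiple of $r^{1-m}+r^{1+m}$, we find
\[
q_1=0,\qquad q_0=\eta_\infty^{1/2}(r\p_r)^2\eta_\infty^{-1/2}
=\frac{(m-1)^2+(m+1)^2r^{2m}}{1+r^{2m}} .
\]
Therefore, $e_1=0$ and $e_0=\p_rq_0>0$ at $U_0$. For $U$ near $U_0$, the
function $b=e_1/e_0$ is small in $C^1$, and $\mathcal{I}$ contains the
operators
\[
1+b\p_\varphi,\qquad
\p_\varphi\circ(1+b\p_\varphi)-bQ=-bq_0+(1+\p_\varphi b-bq_1)\p_\varphi .
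\]
The matrix of their coefficients is close to the identity. Hence,
$1\in\mathcal{I}$.

The space $C^\infty(\mathcal{K})$ and its subspace of functions flat at
$\p\mathcal{K}$ are tame, and nonlinear differential operators are smooth tame
maps, see \cite[Sections II.1.3, II.2.2]{Ha}. Consider the map
\[
(U,U')\mapsto\big(U,\ \mathcal{F}(U+U')-\mathcal{F}(U)\big),
\]
where the second components are flat at $\p\mathcal{K}$. Differential
operators preserve flatness, so the Nash--Moser theorem shows that this map is
open near $(U_0,0)$. Let $\tilde U_j=\chi U_j^-+(1-\chi)U_j^+$, where
$\chi=1$ near $r=r_1$ and $\chi=0$ near $r=r_2$. Then $\tilde U_j\to U$, and
$\mathcal{F}(\tilde U_j)$ vanishes near $\p\mathcal{K}$ and tends to zero.
Hence, there are flat $U_j'\to0$ with $\mathcal{F}(\tilde U_j+U_j')=0$.
\end{proof}

For finite $L$, let $\Omega=\T\setminus\{|z|\le r_0\}$. We extend
$U_{L,\delta}$ to $\Omega$ by $(\eta_L,\eta_L)$, and denote by $\theta_L\ge0$
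the function \eqref{eq_theta}. This medium does not satisfy \eqref{eq_pos}
yet: $\theta_L$ vanishes outside the disc $|z|\le r_3$, and the density
vanishes at the zeros $z_j$ of $F:=\Phi_L'$. For large $L$, these zeros lie
outside that disc. Let $d_j$ be their multiplicities.

\begin{prop}
\label{prop_ext}
Fix $L<\infty$ and $\delta$ as in Lemma \ref{lem_collar}. For small $\eps>0$,
there is a smooth medium on $\Omega$, together with $A$ and $\Gamma$, which
satisfies all the assumptions of Proposition \ref{prop_flat} concerning the
points of $\Omega$. On $\mathcal{K}$ it has $\nu=1$, $A=0$, and is given by a
solution of \eqref{eq_F} which tends to $U_{L,\delta}$ in
$C^\infty(\mathcal{K})$ as $\eps\to0$.
\end{prop}

\begin{proof}
\emph{Choice of the moduli.} Let $\theta=\theta_L+\eps$. We take $\nu=1$ and
$A=0$ outside small disjoint discs $t:=|z-z_j|^2\le t_*$, in which
$\theta=\eps$. In each disc we use \eqref{eq_ansatz}, centered at $z_j$, for
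$\nu$ and $A$ only. Then \eqref{eq_S1} is the second equation of
\eqref{eq_ode}. Let $\chi_1,\chi_2\in C_0^\infty([0,t_*))$, where $\chi_1=1$
near $0$, and $\chi_2\not\equiv0$ is supported to the right of the support of
$\chi_1$. Put
\[
p_0=-\frac{\eps^3t}{1+\eps^3t},\qquad
n=\frac{1-\eps}\eps\,\chi_1p_0+\eps b\chi_2,
\]
where $b\ge0$ is a constant. As $\dot p_0=p_0(1+p_0)$, the function $p_0$
solves the equation for $p$ on an interval starting at $0$ on which
$\chi_1=1$. There $p_0=\theta\zeta$, that is, $X=0$. Let $p$ be the
continuation of this solution. Then $\tilde p=\eps^{-3}p$ satisfies
$\dot{\tilde p}=\tilde p(1-n)+(\eps^2\tilde p+n/\eps)^2$, so that, locally
uniformly in $b$,
\[
\frac{\tilde p(t_*)}{t_*}\to-1+b^2\int\chi_2^2\,t^{-2}dt\quad
\textrm{as }\eps\to0 .
\]
Hence, $p(t_*)=0$ for some bounded $b=b(\eps)$, and then $p=n=0$ near $t_*$. We
normalize $\nu$ by $\nu(t_*)=1$. Thus, \eqref{eq_S1} holds on $\Omega$, the
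function $X$ vanishes in fixed neighborhoods of the points $z_j$, and
$(\nu,A,\theta)\to(1,0,\theta_L)$ in $C^\infty(\overline\Omega)$.

\emph{Choice of the density.} We look for $\eta=|F|^2e^v$ and $\Gamma=F^2g$,
with $v$ real. The equations \eqref{eq_S3} and \eqref{eq_S2} become
\begin{equation}
\label{eq_vg}
\begin{aligned}
&\p\db v+(\mu-\beta)|F|^2e^v+|g|^2e^{-2v}=2\Re\p(\beta A)+|X|^2,\\
&\db g-2\beta Ag+\beta\overline F^2e^{2v}
=F^{-2}\big(\eta\p X-X\p\eta+2\beta\overline AX\eta\big).
\end{aligned}
\end{equation}
The coefficients are smooth on $\overline\Omega$, since $X=0$ near the zeros of
$F$. For $\eps=0$, we have a smooth solution, given by $U_{L,\delta}$.

The linearization at this solution is $(\p\db,\db)$ plus a real-linear term of
order zero. We claim that it maps $H^4(\Omega)\times H^3(\Omega)$ onto
$H^2(\Omega)\times H^2(\Omega)$; no boundary conditions are imposed. The
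principal part is onto, as one sees by extending the data to $\T$ with mean
zero. The remainder is compact, so the range is closed. A functional vanishing
on the range is a pair $f=(f_1,f_2)$ of distributions on $\T$, supported in
$\overline\Omega$. Extending the coefficients smoothly to $\T$, we find that
$\p\db f_1$ and $\db f_2$ are linear combinations of $f_1,f_2,\bar f_2$ with
smooth coefficients. Hence, $f$ is smooth and
$|\Delta f|\le C(|f|+|\nabla f|)$. Since $f=0$ in a disc, $f=0$ by the unique
continuation theorem \cite{Ar}. The claim follows.

The system \eqref{eq_vg} commutes with the reflection
$(v(z),g(z))\mapsto(v(\bar z),\overline{g(\bar z)})$. By averaging, the
linearization is also onto between the invariant subspaces. The implicit
function theorem now gives invariant solutions of \eqref{eq_vg} for small
$\eps$, which converge as $\eps\to0$ to the solution for $\eps=0$. By elliptic
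regularity, they are smooth and converge in $C^\infty(\Omega)$. In particular,
the condition (ii) of Proposition \ref{prop_flat} holds.

Let us check that $\rho>0$. In the fixed neighborhoods of the $z_j$, where
$p=p_0=\theta\zeta$, the formula \eqref{eq_eta} gives
\[
\nu\rho=\mu\eta+\frac{\theta(1-\theta)\zeta^2-\dot n}t
\ge-\frac{\dot n}t=\frac{(1-\eps)\eps^2}{(1+\eps^3t)^2}>0 .
\]
Outside these neighborhoods, $\rho$ converges uniformly as $\eps\to0$ to a
function with a positive lower bound.

Finally, on $\mathcal{K}$ the function $\db\Gamma$ is real, so the form
$\Re(\Gamma\,dz)$ is closed. It is invariant under $z\mapsto\bar z$, which
reverses the orientation of the circles $|z|=r$. Hence, it is exact, and
$\Gamma=\p(W-\eta)$ with a single-valued real $W$. With a suitable additive
constant in $W$, we get $(W,\eta)\to U_{L,\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
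Fix $\delta>0$ so small that Proposition \ref{prop_glue} applies to
$U=U_{\infty,\delta}$, and Proposition \ref{prop_core} applies to the value
$S$ of $(E,k,\gamma)$ for $U$ at $r_0$. This is possible by Lemma
\ref{lem_collar}.

Take admissible solutions from Proposition \ref{prop_core}, whose final states
tend to $(0,0,S)$. Dilate them so that they end at $t_0$, and normalize them by
$\nu(t_0)=1$. Continue them up to $r=r_2$ with $n=p=0$ and $R=E>0$. In doing
so, let $\theta$ pass, on shorter and shorter intervals, to the function
$\theta$ of the solution $U$. By continuous dependence, we obtain admissible
solutions on the disc $r\le r_2$, which are given on $\mathcal{K}$ by
solutions $U_j^-\to U$ of \eqref{eq_F}.

Next, let $L_j\to\infty$, and apply Proposition \ref{prop_ext} with $L=L_j$
and with $\eps$ sufficiently small, depending on $j$. By Lemma
\ref{lem_collar}, we obtain exterior solutions which are given on
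$\mathcal{K}$ by $U_j^+\to U$.

Let $U_j\to U$ be the solutions from Proposition \ref{prop_glue}. For $U$ we
have $\eta>0$ and $0<\theta<1/4$ on the compact set $\mathcal{K}$, so the same
holds for $U_j$ when $j$ is large. Fix such a $j$. On the torus with $L=L_j$,
use the admissible solution for $r\le r_1$, the solution $U_j$ on
$\mathcal{K}$, and the exterior solution elsewhere. The resulting functions
$\lambda,\mu,\rho$ are smooth and satisfy \eqref{eq_pos}. The condition (i) of
Proposition \ref{prop_flat} holds by Lemma \ref{lem_center}, and the other
assumptions hold by construction. Hence, $4$ is an eigenvalue of
$\mathcal{L}$, necessarily of infinite multiplicity.
\end{proof}

\end{document}
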